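\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rems}[theorem]{Remarks}

\newcommand{\HH}{\mathrm{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\Olog}{\Omega^1_X(\log D)}

\title{Logarithmic symmetric differentials from unitary local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
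We prove that the fundamental group of a smooth quasi-projective complex variety without logarithmic symmetric differentials has Kazhdan's property (T). No assumption is made on linear representations or on the monodromy at infinity. The proof produces logarithmic one-forms with values in unitary local systems of infinite rank, and then removes the coefficients. We also show that the logarithmic cotangent bundle is pseudo-effective whenever the fundamental group is infinite.
\end{abstract}

\section{Statement of the main results}

Let $X$ be a connected smooth projective complex variety, $D\subset X$ be a simple normal crossing divisor, and $U:=X\setminus D$. A logarithmic symmetric differential is a section of $S^m\Olog$ with $m\geq 1$. Esnault asked, for $D=\emptyset$, whether an infinite fundamental group forces the existence of a non-zero one. Non-abelian Hodge theory gives a positive answer, for any $D$, when $\pi_1(U)$ has a linear representation with infinite image. See Remarks \ref{former} for a discussion of earlier work.

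This paper concerns open varieties whose fundamental group may have no such representation. Our main result is the following.

\begin{theorem}\label{main}
If $\pi_1(U)$ does not have property (T), then $\HH^0(X,S^m\Olog)\neq 0$ for some $m\geq 1$.
\end{theorem}

The standard consequences of property (T), cf.\ \cite{BHV,NiR}, then give the

\begin{cor}
Assume that $(X,D)$ has no non-zero logarithmic symmetric differential. Then every quotient of $\pi_1(U)$ which is amenable, or has the Haagerup property, is finite. Moreover, every action of $\pi_1(U)$ on a tree or on a $\mathrm{CAT}(0)$ cube complex has bounded orbits.
\end{cor}

A unitary representation of $\pi_1(U)$ on a Hilbert space $\cV$ defines a local system on $U$, also denoted by $\cV$. If $\cE$ is a vector bundle on $X$, we call a holomorphic section of $\cE_{|U}\otimes\cV$ \emph{bounded} if its norm, computed with a smooth metric on $\cE$ over $X$, is bounded. Theorem \ref{main} follows from the next two results.

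\begin{theorem}\label{forms}
Let $\Gamma$ be a quotient of $\pi_1(U)$ without property (T). There exist a unitary representation $\cV$ of $\Gamma$ and a non-zero bounded section of $\Olog\otimes\cV$ which is a closed one-form.
\end{theorem}

\begin{theorem}\label{untwist}
Assume that every finite-dimensional complex representation of $\pi_1(U)$ has finite image. Let $\cL$ be a line bundle on $X$. If $\cL\otimes\cV$ has a non-zero bounded section for some unitary local system $\cV$, then a positive power of $\cL$ has a non-zero section on $X$.
\end{theorem}

The difficulty in Theorem \ref{forms} lies at the boundary. The spectrum of a local monodromy can accumulate at $1$, so that there may be no equivariant map of finite energy, even when all residues vanish. Instead of looking for a harmonic map, we build a class of maps of possibly infinite energy for which the Bochner formula has no boundary term.

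\medskip

The same method gives a non-linear counterpart of the weak positivity theorem for $\Olog$ proved in \cite[\S 1]{Bru}, and of the conjecture on log general type stated there. A homomorphism $\pi_1(U)\to\Gamma$ is called \emph{generically large} if the fundamental group of a desingularization of $Z$ has infinite image in $\Gamma$, for every closed irreducible $Z\subset U$ of positive dimension through a very general point. We call a vector bundle $\cE$ big (resp.\ pseudo-effective) when $\cO_{\bP(\cE)}(1)$ is.

\begin{theorem}\label{large}
Assume that $b_1(U)=0$ and that $\pi_1(U)$ has a generically large homomorphism onto an infinite simple group without property (T). Then $\Olog$ is weakly positive and big, and $K_X+D$ is big.
\end{theorem}

For arbitrary groups, one has a numerical statement.

\begin{theorem}\label{psef}
If $\pi_1(U)$ is infinite, then $\Olog$ is pseudo-effective.
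\end{theorem}

\begin{rems}\label{former}
\begin{enumerate}
\item Suppose that $\pi_1(U)$ has a finite-dimensional representation with infinite image, over any field. Then $(X,D)$ has a non-zero logarithmic symmetric differential. This is due to Brunebarbe--Klingler--Totaro \cite{BKT} for $D=\emptyset$ and to Brotbek--Daskalopoulos--Deng--Mese \cite{BDDM} in general, and it is used in the proof of Theorem \ref{main}. The linear conjecture of \cite{Bru} was proved by Cadorel--Deng--Yamanoi \cite{CDY}. For compact K\"ahler manifolds with arbitrary infinite fundamental group, Brunebarbe--Campana \cite{BC} obtain a non-zero section of some $S^m\Omega^p_X$, with no control on $p$.

\item For $D=\emptyset$, Theorem \ref{forms} goes back to Mok \cite{Mok95} and Korevaar--Schoen \cite{KS}. The logarithmic Hodge theory of unitary local systems of finite rank is due to Timmerscheidt \cite{Tim}. The idea of extracting a fibration from a Hilbert space valued form is Mok's \cite{Mok00}, and our use of transverse Killing fields is modelled on Molino's theory \cite{Mol}. Theorem \ref{psef} is an application to the diagonal of the $L^2$ method of Napier--Ramachandran \cite{NR}.

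\item Our results do not settle Esnault's question. Together with \cite{BDDM}, they reduce its logarithmic version to infinite Kazhdan groups all of whose linear representations have finite image. For these groups we only obtain Theorem \ref{psef}.
\end{enumerate}
\end{rems}

\section{A review of unitary local systems of arbitrary rank}

Hilbert spaces are complex and, except for one ultrapower, separable. We set $n:=\dim X$ and $dd^c:=\frac{i}{2\pi}\partial\db$.

\subsection{Logarithmic coordinates}
For each component $D_i$ of $D$, let $\delta_i<e^{-1}$ be the squared norm of the canonical section of $\cO_X(D_i)$ for a smooth metric. Set $\delta:=\prod\delta_i$.

An \emph{adapted polydisc} is a coordinate polydisc $B=\{|z_j|<e^{-1}\}$, with coordinates defined near its closure, such that $D\cap B=\{z_1\cdots z_l=0\}$. We put
\[
\tau_j:=\log z_j=-\ell_j+i\theta_j\quad(j\leq l),\qquad \tau_j:=z_j\quad(j>l).
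\]
The $d\tau_j$ form a frame of $\Olog$. Over a smaller polydisc, every point of $B\setminus D$ is the center of an embedded $\tau$-polydisc of fixed radius, on which $\delta$ varies by a bounded factor.

For $C$ large and $\omega$ a K\"ahler form on $X$, the form
\[
\omega_P:=C\omega-\sum_i dd^c\log(-\log\delta_i)
\]
is a complete K\"ahler form of finite volume on $U$. It is locally quasi-isometric to $\sum_{j\leq l}\ell_j^{-2}|d\tau_j|^2+\sum_{j>l}|d\tau_j|^2$. We will also use the following property:
\begin{equation}\label{damp}
\text{for $j\leq l$, each coefficient of $\omega_P$ involving $d\tau_j$ or $d\overline{\tau}_j$ is $O(\ell_j^{-2})$.}
\end{equation}
To see it, apply the identity $-dd^c\log f=f^{-2}df\wedge d^cf-f^{-1}dd^cf$ to $f=-\log\delta_i$. Locally this function is smooth or differs from some $2\ell_j$ by a smooth function, and $dz_j=z_jd\tau_j$.

\subsection{Bounded sections}

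\begin{lem}\label{bounded}
Let $\cE$ be a vector bundle on $X$ and $s$ be a holomorphic section of $\cE\otimes\cV$ on $U$.
\begin{enumerate}
\item The section $s$ is bounded if and only if $\int_U\|s\|^2\delta^{\epsilon-1}\omega^n<\infty$ for all $\epsilon>0$.
\item If $s\neq0$ is bounded, then $\log\|s\|^2$ extends to a quasi-plurisubharmonic function on $X$, and the zero set of $s$ is algebraic.
\end{enumerate}
\end{lem}

\begin{proof}
We work in a holomorphic frame of $\cE$ on an adapted polydisc, so that $\log\|s\|$ is plurisubharmonic. If the integrals are finite, the mean value inequality on $\tau$-polydiscs gives $\|s\|=O(\delta^{-\epsilon})$ for all $\epsilon>0$. Thus $\|s\|\,|z_1\cdots z_l|^\epsilon$ tends to zero along $D$ and extends as a plurisubharmonic function. On a smaller polydisc it is bounded by its maximum on the distinguished boundary. Letting $\epsilon\to0$ shows that $s$ is bounded. The converse is clear.

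The extension in (2) is Riemann's theorem. The zeros of $s$ are the points of $U$ where $\log\|s\|^2$ has Lelong number at least $1$. They form an algebraic set by Siu's theorem \cite{Siu}.
\end{proof}

\subsection{Two external results}

\begin{theorem}[Mok, Korevaar--Schoen, Shalom, cf.\ {\cite{Sha,BHV}}]\label{shalom}
Let $\Gamma$ be a group with a finite generating set $S$ and without property (T). There is an affine isometric action of $\Gamma$ on a Hilbert space $\cV$, with unitary linear part, such that
\[
\inf_{v\in\cV}\ \max_{\gamma\in S}\|\gamma\cdot v-v\|>0.
\]
\end{theorem}

\begin{theorem}[H\"ormander, Demailly, cf.\ {\cite{Dem}}]\label{L2}
Let $M$ be a complex manifold of dimension $d$ admitting a complete K\"ahler metric. Let $\cL$ be a line bundle with a possibly singular hermitian metric, whose curvature is at least a K\"ahler form $\omega'$. Let $v$ be a $\db$-closed $\cL$-valued $(d,1)$-form with $\int|v|^2_{\omega'}\omega'^d<\infty$. Then $v=\db u$ for some $u$ with $\int|u|^2\leq C_d\int|v|^2_{\omega'}\omega'^d$.
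\end{theorem}

The proof rests on the Bochner--Kodaira--Nakano inequality. It applies unchanged after tensoring with a unitary local system of any rank.

\section{Equivariant maps near the boundary}

Fix an affine isometric action $\gamma\cdot v=\rho(\gamma)v+b(\gamma)$ of $\pi_1(U)$ on $\cV$. If $F:\widetilde U\to\cV$ is a smooth equivariant map on the universal cover, then $dF$ is a one-form on $U$ with values in the local system defined by $\rho$.

\subsection{Local models}
Let $B$ be an adapted polydisc, and lift the universal cover of $B\setminus D$ to $\widetilde U$. The meridians $\mu_1,\dots,\mu_l$ commute. Hence $\rho(\mu_j)=e^{2\pi i\Lambda_j}$ for commuting self-adjoint operators $\Lambda_j$ with spectrum in $[-\frac12,\frac12]$.

Write $\Lambda_j=\Lambda_j^+-\Lambda_j^-$ for the decomposition into positive and negative parts. Set $|\Lambda|:=(\sum\Lambda_j^2)^{1/2}$ and $e_j:=\rho(\mu_j)-1$. Decompose $b(\mu_j)=b_j^0+b_j'$ along $\ker|\Lambda|$ and its orthogonal complement.

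The cocycle relation gives $e_jb_k'=e_kb_j'$. Since $\sum e_k^*e_k\geq16|\Lambda|^2$, bounded functional calculus defines a vector
\[
w:=\sum_k|\Lambda|\Big(\sum_j e_j^*e_j\Big)^{-1}e_k^*\,b_k'\ \in(\ker|\Lambda|)^\perp,
\]
and $b_j'=e_j|\Lambda|^{-1}w$ for all $j$. Here and below, $|\Lambda|^{-1}$ only occurs inside bounded functions of the $\Lambda_j$. Set
\[
M:=\exp\sum_{j\leq l}\big(\tau_j\Lambda_j^++\overline\tau_j\Lambda_j^-\big)=\exp\sum_{j\leq l}\big(i\theta_j\Lambda_j-\ell_j|\Lambda_j|\big),
\]
\[
\Phi:=(M-1)|\Lambda|^{-1}w+\frac1{2\pi}\sum_{j\leq l}\theta_jb_j^0.
\]
Adding $2\pi$ to $\theta_j$ changes $M$ into $\rho(\mu_j)M$ and $\Phi$ into $\mu_j\cdot\Phi$.

\begin{defin}
An equivariant map $F$ is \emph{admissible} if, on every adapted polydisc $B$, it has the form $F=\Phi+Mg$, where $g:B\to\cV$ is smooth across $D$.
\end{defin}

\begin{lem}
Admissible maps exist.
\end{lem}

\begin{proof}
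The condition is preserved by gluing with a smooth partition of unity on $X$. It therefore suffices to show that it is locally independent of the choices made.

Changing the lift conjugates the linear data and replaces the origin of $\cV$ by a vector $a$. This changes $\Phi$ by $Ma$.

Replacing each $z_j$, $j\leq l$, by $z_je^{h_j}$ multiplies $M$ by the smooth invertible operator $N=\exp\sum(h_j\Lambda_j^++\overline h_j\Lambda_j^-)$. It changes $\Phi$ by
\[
M\Big((N-1)|\Lambda|^{-1}w+\frac1{2\pi}\sum\mathrm{Im}(h_j)\,b_j^0\Big).
\]

Finally, consider a point where $z_l\neq0$, and let $M',\Phi'$ be built from $\mu_1,\dots,\mu_{l-1}$ only. Near this point $M=M'N$ with $N=\exp(\tau_l\Lambda_l^++\overline\tau_l\Lambda_l^-)$ smooth and invertible, and
\[
\Phi-\Phi'=M'\Big((N-1)|\Lambda|^{-1}w+\frac1{2\pi}\theta_lb_l^0\Big).
\]
In both formulas the expression in parentheses is smooth across $D$.
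\end{proof}

\begin{lem}\label{estimates}
Let $F$ be admissible, and put $F_{j\bar k}:=\partial^2F/\partial\tau_j\partial\overline\tau_k$. The following estimates hold uniformly on every compact subset of an adapted polydisc, away from $D$.
\begin{enumerate}
\item The first $\tau$-derivatives of $F$ are bounded. For $j\leq l$, $\partial F/\partial\ell_j\to0$ as $\ell_j\to\infty$.
\item The $F_{j\bar k}$ are bounded. For $j\leq l$ and any $k$, the coefficients $F_{j\bar k}$ and $F_{k\bar j}$ are $o(\ell_j^{-1})$ as $\ell_j\to\infty$, and $F_{j\bar j}=O(|z_j|)$.
\end{enumerate}
Moreover, $dd^cF$ is square integrable on $(U,\omega_P)$.
\end{lem}

\begin{proof}
For $j\leq l$ we have $\partial M/\partial\tau_j=\Lambda_j^+M$ and $\partial M/\partial\overline\tau_j=\Lambda_j^-M$. Note that $\Lambda_j^+\Lambda_j^-=0$. Hence, for $j,k\leq l$,
\[
\frac{\partial\Phi}{\partial\ell_j}=-M|\Lambda_j||\Lambda|^{-1}w,\qquad
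\Phi_{j\bar k}=M\Lambda_j^+\Lambda_k^-|\Lambda|^{-1}w.
\]
By dominated convergence, the uniformly bounded operators $\mathbf 1_{\Lambda_j\neq0}\,e^{-\ell|\Lambda_j|}$ and $\ell|\Lambda_j|e^{-\ell|\Lambda_j|}$ tend strongly to $0$ as $\ell\to\infty$. The convergence is uniform on compact subsets of $\cV$, such as the sets of values of $g$ and its derivatives. A derivative of $g$ in $\tau_j$ or $\overline\tau_j$ is $O(|z_j|)$. This proves (1) and (2).

The same computation shows that $dd^c(Mg)$ is bounded for $\omega_P$, hence square integrable. For $j\neq k$, the squared $L^2$-norm of $\Phi_{j\bar k}\,d\tau_j\wedge d\overline\tau_k$ is bounded by a constant times the integral, against the spectral measure of $w$, of
\[
\frac{\lambda_j^2\lambda_k^2}{|\lambda|^2}\int_0^\infty\!\!\int_0^\infty e^{-2|\lambda_j|\ell_j-2|\lambda_k|\ell_k}\,d\ell_j\,d\ell_k=\frac{|\lambda_j\lambda_k|}{4|\lambda|^2}\leq1.\qedhere
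\]
\end{proof}

\subsection{The Bochner formula}
Let $\Delta F$ denote the trace of $dd^cF$ with respect to $\omega_P$. We normalize norms so that $|\beta|^2$ is the sum of the squared eigenvalues of a real $(1,1)$-form $\beta$. The form $dF$ need not be square integrable, so the next statement does not follow from completeness alone.

\begin{prop}\label{bochner}
Every admissible map satisfies $\|dd^cF\|_{L^2}=\|\Delta F\|_{L^2}$.
\end{prop}

\begin{proof}
We may assume $n\geq2$. We pair values in $\cV$ using the real part of the inner product. Pointwise,
\[
n(n-1)\,\langle dd^cF\wedge dd^cF\rangle\wedge\omega_P^{n-2}=\big(|\Delta F|^2-|dd^cF|^2\big)\,\omega_P^n.
\]
Let $\chi$ be a smooth function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\chi_R:=\prod_i\chi(-R^{-1}\log\delta_i)$. By Stokes' formula and Lemma \ref{estimates}, it is enough to show that
\begin{equation}\label{boundary}
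\int_U\big|d\chi_R\wedge\langle d^cF\wedge dd^cF\rangle\wedge\omega_P^{n-2}\big|\longrightarrow0\qquad(R\to\infty).
\end{equation}
This is a local question on $X$.

In an adapted polydisc, all $\ell_k$ are $O(R)$ on the support of $\chi_R$. The form $d\chi_R$ is a sum of terms $R^{-1}c_j(d\ell_j+\sigma_j)$. Here $\sigma_j$ is smooth across $D$, and $c_j$ is bounded and supported where $\ell_j$ is comparable to $R$.

Expand the integrand using $d\ell_k,d\theta_k$ for $k\leq l$, and the remaining coordinates. All coefficients are $O(R^{-1})$. In a given term, call an index $k\leq l$ \emph{damped} in either of the following cases:
\begin{itemize}
\item one of $d\ell_k,d\theta_k$ comes from $\omega_P^{n-2}$ or from some $\sigma_j$;
\item both come from $dd^cF$.
\end{itemize}
By \eqref{damp} and Lemma \ref{estimates}(2), each damped index contributes an integrable factor $O(\ell_k^{-2})$. For an undamped index, the two differentials come from two different factors among $d\chi_R$, $d^cF$ and $dd^cF$. In particular, there are at most two undamped indices.

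If there is none, the integral of the term is $O(R^{-1})$.

Suppose that there is exactly one, say $k$. If one of its differentials comes from $dd^cF$, the integral is $O(R^{-1}\int_1^{CR}d\ell/\ell)=O(R^{-1}\log R)$. Otherwise $d\ell_k$ comes from $d\chi_R$, and $d\theta_k$ comes from $d^cF$. The coefficient of $d\theta_k$ in $d^cF$ is a constant multiple of $\partial F/\partial\ell_k$, and $\ell_k$ is comparable to $R$. By Lemma \ref{estimates}(1), the integral is $R^{-1}\cdot o(1)\cdot O(R)=o(1)$.

Suppose finally that there are two. Then $d\chi_R$ supplies $d\ell_j$ for one of them, and $dd^cF$ supplies a differential for each of them. As $\ell_j$ is comparable to $R$, the coefficient of $dd^cF$ is $o(R^{-1})$. The integral is $R^{-1}\cdot o(R^{-1})\cdot O(R^2)=o(1)$. This proves \eqref{boundary}.
\end{proof}

\section{Proof of Theorem \ref{forms}}

If $\Gamma$ has infinite abelianization, then $b_1(U)>0$. By \cite{Del}, logarithmic one-forms are closed and
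\[
b_1(U)=h^0(X,\Olog)+h^0(X,\Omega^1_X).
\]
So the trivial representation works. Assume from now on that the abelianization is finite.

Take the affine action given by Theorem \ref{shalom}. The component of its cocycle along the $\rho$-invariant vectors is a homomorphism, hence zero. We may therefore assume that $\rho$ has no non-zero invariant vector.

\begin{lem}
There are admissible maps $F_\nu$, $\nu\geq1$, with $\|dd^cF_\nu\|_{L^2}\to0$.
\end{lem}

\begin{proof}
An $L^2$ section of $\cV$ orthogonal to $\Delta\,\mathcal C_c^\infty(U,\cV)$ is harmonic. Since $\omega_P$ is complete, integration by parts shows that it is parallel, hence zero. Thus $\Delta\,\mathcal C_c^\infty(U,\cV)$ is dense in $L^2$.

Given an admissible $F$, choose compactly supported sections $G_\nu$ with $\Delta G_\nu\to\Delta F$. Then apply Proposition \ref{bochner} to $F_\nu:=F-G_\nu$.
\end{proof}

Choose finitely many adapted polydiscs $B$, together with smaller concentric polydiscs $B'$ which cover $X$. Let $K\subset U$ be a compact domain containing a neighborhood of the distinguished boundary of each $B'$. After enlarging $K$, we have
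\begin{equation}\label{lower}
\|dF_\nu\|_{L^2(K)}\geq c>0.
\end{equation}
Indeed, let $v_\nu$ be the mean of $F_\nu$ on a fixed small ball of $\widetilde U$. Its mean on the translate by $\gamma$ is $\gamma\cdot v_\nu$. Apply Poincar\'e's inequality on a relatively compact connected domain containing the ball and its translates by lifts of the generators. This bounds $\|\gamma\cdot v_\nu-v_\nu\|$ by $C\|dF_\nu\|_{L^2(K)}$, and \eqref{lower} follows from Theorem \ref{shalom}.

Consider the $(1,0)$-forms
\[
\alpha_\nu:=c_\nu\big(\partial F_\nu,\ \overline{\db F_\nu}\big)
\]
with values in $\cV\oplus\overline\cV$, where $c_\nu>0$ is chosen so that $\|\alpha_\nu\|_{L^2(K)}=1$. The $c_\nu$ are bounded by \eqref{lower}. Hence $\partial\alpha_\nu=0$ and $\|\db\alpha_\nu\|_{L^2}\to0$.

\begin{lem}\label{approx}
Let $a_\nu$ be a coefficient of $\alpha_\nu$ in the frame $(d\tau_j)$, and let $0<\epsilon<1$. There are holomorphic sections $h_\nu$ of $\cV\oplus\overline\cV$ on $B\setminus D$ such that $a_\nu-h_\nu\to0$ in $L^2_{\mathrm{loc}}(B\setminus D)$ and, for $\nu$ large,
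\[
\|h_\nu\|\leq C\,|z_1\cdots z_l|^{-\epsilon}\quad\text{on }B'\setminus D.
\]
The constant $C$ is independent of $\nu$ and $\epsilon$.
\end{lem}

\begin{proof}
Let $d\lambda$ be the Lebesgue measure in the coordinates $\tau$, and set
\[
\varphi:=\epsilon\sum_{j\leq l}\ell_j-\sum_{j\leq l}\log\ell_j+|z|^2.
\]
Then $dd^c\varphi\geq c\,\omega_P$ and $e^{-\varphi}d\lambda\leq C_\epsilon\,\omega_P^n$. We trivialize the canonical bundle of the Stein manifold $B\setminus D$ by $d\tau_1\wedge\dots\wedge d\tau_n$. Theorem \ref{L2} gives $u_\nu$ with $\db u_\nu=\db a_\nu$ and
\[
\int\|u_\nu\|^2e^{-\varphi}d\lambda\leq C_\epsilon\|\db\alpha_\nu\|_{L^2}^2\longrightarrow0.
\]

Put $h_\nu:=a_\nu-u_\nu$. Each $a_\nu$ is bounded by Lemma \ref{estimates}, so $h_\nu\in L^2(e^{-\varphi}d\lambda)$. The mean value inequality gives $\|h_\nu\|=O(|z_1\cdots z_l|^{-\epsilon/2})$ near $\overline{B'}$, with a constant depending on $\nu$. Therefore $\|h_\nu\|\,|z_1\cdots z_l|^\epsilon$ extends across $D$ as a plurisubharmonic function.

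On $B'$ this function is bounded by its maximum on the distinguished boundary. That maximum is at most $C$ for $\nu$ large, by the mean value inequality and the normalization of $\alpha_\nu$ on $K$.
\end{proof}

Fix a non-principal ultrafilter. Let $\mathcal W$ be the corresponding ultrapower of $\cV\oplus\overline\cV$, which is a unitary representation of $\Gamma$. By Cauchy's estimates, each sequence $(h_\nu)$ of Lemma \ref{approx} defines a holomorphic section of $\mathcal W$ on $B'\setminus D$.

Two holomorphic approximations of $\alpha_\nu$ differ by a sequence which tends to zero in $L^2_{\mathrm{loc}}$, hence locally uniformly. The sections obtained are therefore independent of $\epsilon$, and they are the coefficients of a global holomorphic $\mathcal W$-valued one-form $\alpha$ on $U$.

Letting $\epsilon\to0$ in Lemma \ref{approx} shows that $\alpha$ is bounded. It is closed because $\partial\alpha_\nu=0$. The $h_\nu$ are equicontinuous on compact subsets of $B'\setminus D$, so $\|\alpha\|_{L^2(K)}=1$. Finally, we replace $\mathcal W$ by the closed span of the values of $\alpha$, which is separable and $\Gamma$-invariant. This completes the proof of Theorem \ref{forms}.

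\section{The foliation attached to a bounded section}\label{foliation}

Let $\cL$ be a line bundle on $X$, and $\cV$ be a unitary representation of a quotient $\Gamma$ of $\pi_1(U)$. Let $s\neq0$ be a bounded section of $\cL\otimes\cV$. We assume that the values of $s$ span a dense subspace of $\cV$. By the identity principle, so do the values of any germ of $s$.

Away from its zeros, $s$ defines an equivariant holomorphic map $[s]$ from the $\Gamma$-cover of $U$ to the space of lines in $\cV$. The pull-back of the Fubini--Study form descends to a real-analytic semi-positive form $\eta$. We call its generic rank $r$ the \emph{rank of $s$}.

\begin{lem}\label{algebraic}
\begin{enumerate}
\item The form $\eta$ is smooth of rank $r$ on a dense Zariski open set $U'\subset U$, and its kernel is an algebraic foliation $\cF$.
\item The form $\eta$ is integrable and closed on $X$, and $c_1(\cL)=[\eta]+[G]$ for an effective $\bR$-divisor $G$.
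\item We have $\int_{U'}\eta^r\wedge\omega^{n-r}<\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
The expression $w:=s\wedge(ds)^r$ does not depend on the local frame of $\cL$ used to differentiate. It defines a section of $\Omega^r_X(\log D)\otimes\cL^{r+1}\otimes\Lambda^{r+1}\cV$, which is bounded by Cauchy's estimates on $\tau$-polydiscs. By Lemma \ref{bounded}, we can take $U':=\{w\neq0\}$.

Locally on $U'$, $w$ is the product of a vector-valued function and a scalar $r$-form defining $\cF$. Contract $w$ with two sections of a sufficiently ample twist of $\Lambda^rT_X(-\log D)$. If the resulting bounded sections $w_1,w_2$ are non-zero, then $w_1=fw_2$ for a meromorphic function $f$ on $U$. These $f$ are the ratios of the Pl\"ucker coordinates of $\cF$, so we must show that they are rational.

By Lemma \ref{bounded}, $f$ is holomorphic and invertible on a Zariski open set. Moreover $\log|f|^2$ is a difference of quasi-plurisubharmonic functions on $X$. Hence $dd^c\log|f|^2$ is a closed current of order zero with algebraic support, that is, an $\bR$-divisor. It follows that $f$ has polynomial growth, so it is rational. This proves (1).

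By Lemma \ref{bounded}, the norm of $s$ defines a closed positive current in $c_1(\cL)$ which equals $\eta$ on $U'$. The Skoda--El Mir theorem and the support theorem give (2). Assertion (3) is the finiteness of non-pluripolar products on compact K\"ahler manifolds \cite[\S 1]{BEGZ}.
\end{proof}

The next proposition is the main step towards Theorem \ref{untwist}. Sections on a finite \'etale cover of $U$ are called bounded if they are so on a simple normal crossing compactification which maps to $X$.

\begin{prop}\label{reduction}
Assume that every finite-dimensional complex representation of $\Gamma$ has finite image, and that the general leaf of $\cF$ is not algebraic. Then there are a finite index subgroup $\Gamma_0\subset\Gamma$ and a direct integral decomposition $\cV=\int^\oplus\cV_\lambda$ into unitary representations of $\Gamma_0$, with the following property. On the cover of $U$ defined by $\Gamma_0$, almost every component $s_\lambda$ of $s$ is a bounded section which is zero or has rank less than $r$.
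\end{prop}

We first prove a lemma. Note that $0<r<n$. On a local transversal to $\cF$ in $U'$, the form $\eta$ is a real-analytic K\"ahler metric, and the holonomy maps are holomorphic isometries. By a Killing field we mean a real vector field whose flow consists of holomorphic isometries.

\begin{lem}\label{killing}
If the general leaf of $\cF$ is not algebraic, then some local transversal carries a non-zero Killing field.
\end{lem}

\begin{proof}
Let $T$ be a ball which is relatively compact in a transversal. Suppose first that every leaf meets $T$ in a finite set. There is then a Borel set $T'\subset T$ of positive measure meeting every leaf at most once. The measure $\eta^r$ is invariant under holonomy. Writing $\cF_x$ for the leaf through $x$, Fubini's theorem gives
\[
\int_{x\in T'}\Big(\int_{\cF_x}\omega^{n-r}\Big)\eta^r\leq\int_{U'}\eta^r\wedge\omega^{n-r}<\infty.
\]
A leaf of finite volume has finitely many plaques in each relatively compact foliated chart, so it is closed in $U'$. Its closure in $X$ is analytic by Bishop's theorem \cite{Bis}, hence algebraic. Algebraic leaves thus fill a set of positive measure. Tangency to $\cF$ is an algebraic condition and the Chow variety has countably many components. So the general leaf is algebraic, contrary to the assumption.

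Some leaf therefore meets $T$ in distinct points $x_0,x_1,\dots$ which converge to a point $x$. Let $h_\nu$ be a holonomy germ sending $x_0$ to $x_\nu$. After extracting a subsequence, the differentials $dh_\nu(x_0)$ converge. The isometries $k_\nu:=h_{\nu+1}h_\nu^{-1}$ are not the identity. They are given by
\[
k_\nu=\exp_{x_{\nu+1}}\circ\, dk_\nu(x_\nu)\circ\exp_{x_\nu}^{-1}.
\]
By analyticity, they extend as holomorphic isometries to a fixed ball around $x$, where they converge to the identity.

In holomorphic coordinates, let $\epsilon_\nu>0$ be the norm of the $1$-jet of $k_\nu-\mathrm{id}$ at $x$. The exponential map expresses an isometry as a smooth function of its $1$-jet at $x$. So the holomorphic maps $(k_\nu-\mathrm{id})/\epsilon_\nu$ are uniformly bounded near $x$. Any limit is a Killing field with non-zero $1$-jet.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reduction}]
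Germs of Killing fields of a real-analytic metric extend along all paths \cite{Nom}. The germs of transverse Killing fields therefore form a local system $\cK$ of finite-dimensional real vector spaces on $U'$. It is non-zero by Lemma \ref{killing}.

We first show that its monodromy factors through $\Gamma$. On a small transversal in the $\Gamma$-cover of $U'$, represent $s$ by a holomorphic map $\sigma$ to $\cV$. Let $\phi_t$ be the flow of a Killing field. The function $\log\|\sigma\circ\phi_t\|-\log\|\sigma\|$ is pluriharmonic. Hence $\|c_t\cdot\sigma\circ\phi_t\|=\|\sigma\|$ for some invertible holomorphic function $c_t$. Polarizing this identity, as in Calabi's rigidity theorem \cite{Cal}, we get a unitary operator $u_t$ with
\begin{equation}\label{calabi}
u_t\,\sigma=c_t\cdot\sigma\circ\phi_t.
\end{equation}

The operator $u_t$ is unique up to a scalar, since a holomorphic function of modulus one is constant. So $t\mapsto u_t$ extends to a homomorphism $\bR\to\mathrm{PU}(\cV)$. This homomorphism determines the Killing field, because $[\sigma]$ is an immersion. By the identity principle, it does not change when the Killing field is continued along a path.

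It follows that $\cK$ is trivial on the $\Gamma$-cover of $U'$. Its monodromy is a representation of $\Gamma$, given by conjugation on the homomorphisms $(u_t)$. By assumption its kernel $\Gamma_0$ has finite index.

Fix a non-zero Killing field. For $\gamma\in\Gamma_0$, the commutator of $u_t$ and $\gamma$ is a scalar which is multiplicative in each of $t$ and $\gamma$. The group $\Gamma_0$ has finite abelianization, as one sees by inducing characters to $\Gamma$. Since $\bR$ is divisible, all these scalars equal $1$.

The $u_t$ with $t\in\bQ$ also commute with one another, because finitely generated subgroups of $\bQ$ are cyclic. Diagonalizing them gives a $\Gamma_0$-equivariant decomposition $\cV=\int^\oplus\cV_\lambda$. Each of these $u_t$ acts by a scalar on almost every $\cV_\lambda$.

By Fubini's theorem, applied to Taylor coefficients and to the integrals of Lemma \ref{bounded}(1), almost every $s_\lambda$ is holomorphic and bounded. When $s_\lambda\neq0$, the map $[s_\lambda]$ is locally constant along $\cF$. By \eqref{calabi}, its restriction to the transversal is invariant under $\phi_t$ for small rational $t$, hence for all small $t$. Its rank is therefore less than $r$.
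\end{proof}

\section{Proofs of Theorem \ref{untwist} and Theorem \ref{main}}

We will use Boucksom's criterion \cite{Bou}. On a compact K\"ahler manifold, the class of a closed positive $(1,1)$-current is big if the current is a K\"ahler form on some non-empty open set.

\begin{proof}[Proof of Theorem \ref{untwist}]
The assumption on $\pi_1(U)$ passes to subgroups of finite index. The Iitaka dimension of $\cL$ is unchanged by a generically finite surjective pull-back. We may thus replace $U$ by a finite \'etale cover.

Among all non-zero bounded sections of $\cL$ with unitary coefficients, on all such covers, choose one of minimal rank $r$. By Proposition \ref{reduction}, the general leaf of its foliation is algebraic. The closures of the general leaves are then the fibres of a rational map to a smooth projective variety $Q$ of dimension $r$.

By flattening, cf.\ \cite[Lemma 7.3]{Vie}, we can choose $Q$ and a smooth projective birational model $\pi:X'\to X$ with two properties. The induced map $q:X'\to Q$ is a morphism. Every prime divisor whose image in $Q$ has codimension at least $2$ is $\pi$-exceptional.

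The argument of Lemma \ref{algebraic}(2) applies on $X'$. It gives $\pi^*c_1(\cL)=[\eta]+[G]$ with $G$ an effective $\bR$-divisor. The form $\eta$ is closed, and its kernel is tangent to the general fibres of $q$, which are irreducible. Hence $\eta=q^*\eta_Q$ generically, for a K\"ahler form $\eta_Q$ on a Zariski open subset of $Q$.

If $\omega'$ is a Hodge form on $X'$, then $\eta_Q$ is a constant multiple of $q_*(\eta\wedge\omega'^{\,n-r})$. So it is a closed positive current on $Q$ with integrable coefficients, and its class lies in $\mathrm{NS}(Q)_\bR$. By Boucksom's criterion, this is the class of an effective $\bR$-divisor. When $r=0$ the class is zero.

We have $q^*\eta_Q=\eta+[G']$ as currents, where $G'$ is an effective $\bR$-divisor which does not dominate $Q$. The generic Lelong numbers of $\eta_Q$ along divisors vanish. Thus no component of $G'$ dominates a divisor of $Q$, and $\pi_*G'=0$. Consequently
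\[
c_1(\cL)=\pi_*q^*[\eta_Q]+\pi_*[G]
\]
is the class of an effective $\bR$-divisor. Being rational, it is also the class of an effective $\bQ$-divisor.

Finally, $b_1(X)=0$ by the assumption on $\pi_1(U)$. Numerically trivial line bundles on $X$ are therefore torsion, and a positive power of $\cL$ has a non-zero section.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\pi_1(U)$ has a finite-dimensional complex representation with infinite image, we apply \cite{BDDM}. Assume that it has none.

Let $P:=\bP(\Olog)$, with boundary the preimage of $D$. The complement of this boundary has fundamental group $\pi_1(U)$. The form given by Theorem \ref{forms} defines a non-zero bounded section of $\cO_P(1)\otimes\cV$. By Theorem \ref{untwist},
\[
\HH^0(X,S^m\Olog)=\HH^0(P,\cO_P(m))\neq0
\]
for some $m\geq1$.
\end{proof}

\section{Proof of Theorem \ref{large}}

Let $\Gamma$ be the simple group in the statement. It has no proper subgroup of finite index. By Malcev's theorem, it has no non-trivial finite-dimensional representation.

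Let $P$ be as above and $P_U$ be the preimage of $U$. Consider the non-zero closed bounded one-forms with values in unitary representations of $\Gamma$, which exist by Theorem \ref{forms}. Choose one, $\alpha$, such that the associated section $s$ of $\cO_P(1)\otimes\cV$ has minimal rank. Almost every component of a closed form in a direct integral is closed. So Proposition \ref{reduction} shows that the general leaf of the foliation of $s$ is algebraic.

Let $Z$ be the closure in $P_U$ of a very general leaf. Let $\Gamma_Z\subset\Gamma$ be the image of the fundamental group of a desingularization of $Z$. The fibration by the leaves is topologically locally trivial over a Zariski open set, so $\Gamma_Z$ is normal. It preserves the line of $\cV$ to which $[s]$ maps a lift of the leaf.

Suppose that $\Gamma_Z=\Gamma$. Since $\Gamma$ is perfect, it acts trivially on this line. The projection of $\alpha$ to the line is then a non-zero logarithmic one-form, which contradicts $b_1(U)=0$. Hence $\Gamma_Z$ is trivial.

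A dominant morphism of smooth varieties induces a homomorphism of fundamental groups whose image has finite index. Generic largeness therefore forces the image of $Z$ in $U$ to be a point.

Near a general point of $U$, write $\alpha=df$ with $f$ a holomorphic map of constant rank to $\cV$. If $f$ had fibres of positive dimension, then the leaves in $P_U$ would project onto them. So $\alpha:T_U\to\cV$ is generically injective. The map $[s]$ is then injective on a general fibre of $P\to X$, and $Z$ is a point. Thus $s$ has rank $\dim P$, and $\cO_P(1)$ is big by Boucksom's criterion.

In particular, an ample line bundle injects into some $S^m\Olog$. By the theorem of Campana--P\u aun \cite{CP}, this implies that $K_X+D$ is big.

Finally, $v\mapsto\log\|\alpha(v)\|$ is plurisubharmonic on $T_U$, and it is locally bounded above on the total space of $T_X(-\log D)$. It therefore defines a singular hermitian metric with semi-negative curvature on $T_X(-\log D)$. By Lemma \ref{bounded} applied to $\Lambda^n\alpha$, this metric is positive definite on a dense Zariski open set. By P\u aun--Takayama \cite[Theorem 2.5.2]{PT}, a vector bundle with a semi-positively curved singular metric is weakly positive at every point where the metric is finite. Applying this to the dual metric shows that $\Olog$ is weakly positive.

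\section{Proof of Theorem \ref{psef}}

Let $Y:=(\widetilde U\times\widetilde U)/\pi_1(U)$ be the quotient by the diagonal action. It is a connected covering of $U\times U$ of infinite degree, so it carries a complete K\"ahler metric. The diagonal of $\widetilde U\times\widetilde U$ defines a closed submanifold $\Delta_U\simeq U$ of $Y$. For a positive hermitian line bundle $A$ on $X$, let $\mathcal H$ be the space of $L^2$ holomorphic sections of $K_Y\otimes(A\boxtimes A)$.

\begin{lem}
For $A$ sufficiently ample, $\mathcal H$ is infinite-dimensional.
\end{lem}

\begin{proof}
Fix $p\in U\times U$ and coordinates $z$ centered at $p$. Let $\psi$ be a function on $X\times X$ which is smooth away from $p$ and equals $2n\log|z|^2$ near $p$. Take $A$ such that the curvature of $A\boxtimes A$ plus $dd^c\psi$ dominates a K\"ahler form.

Let $\tilde p\in Y$ lie over $p$. Cut off a local holomorphic section which does not vanish at $\tilde p$, and correct it using Theorem \ref{L2} with the weight $e^{-\psi}$. The correction vanishes at every point over $p$. We obtain an element of $\mathcal H$ which is non-zero at $\tilde p$ and zero at the other points over $p$. There are infinitely many such $\tilde p$.
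\end{proof}

Let $\sigma\in\mathcal H$ vanish to order exactly $m$ along $\Delta_U$. Its leading term is a non-zero section on $U$ of
\[
\cE_m:=S^m\Olog\otimes\big(\cO_X(K_X+D)\otimes A\big)^{\otimes2}.
\]
We claim that it extends to $X$. In logarithmic coordinates, write $\sigma=f(\tau,\tau')\,d\tau\wedge d\tau'$ times a frame of $A\boxtimes A$. The $\tau$-polydiscs of $U\times U$ lift isomorphically to $Y$, so $f$ is bounded by the mean value inequality. By Cauchy's estimates, the Taylor coefficients of $f(\tau,\tau+\zeta)$ at $\zeta=0$ are bounded. The claim follows from Riemann's extension theorem.

The filtration of $\mathcal H$ by the order of vanishing along $\Delta_U$ is separated, because $Y$ is connected. Its graded pieces inject into the finite-dimensional spaces $\HH^0(X,\cE_m)$. Since $\mathcal H$ is infinite-dimensional, infinitely many of these spaces are non-zero. Hence $c_1(\cO_P(1))$ is a limit of classes of effective $\bQ$-divisors, as required.

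\end{document}
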